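\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\C}{\operatorname{C}}
\newcommand{\D}{\operatorname{D}}
\newcommand{\GW}{\operatorname{GW}}
\newcommand{\Spec}{\operatorname{Spec}}

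\title[Solvability of nonstable $K_1$]{Solvability of nonstable $K_1$ and the normal structure of classical groups over arbitrary commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20G35, 20H25, 19B14, 14F42}
\keywords{classical groups, nonstable $K_1$, normal subgroups, sandwich classification}

\begin{document}

\begin{abstract}
For every commutative ring $R$ and every $n\geq 3$, we prove that $\GL_n(R)/\E_n(R)$ is solvable of derived length at most $2n+2$. Similar bounds hold for the symplectic and spin groups and for the layers of the sandwich classification. Nothing is assumed about the dimension or the stable rank of $R$. If $R$ contains a field in which $-1$ is a sum of squares, we also determine the normal subgroups of $\GL_n(R)$ up to quotients of bounded exponent.
\end{abstract}

\maketitle

\section{Introduction}
In 1964, H. Bass \cite{bass} described, under a stable rank condition, the subgroups of $\GL_n(R)$ that are \emph{E-normal}, that is, normalized by the elementary subgroup $\E_n(R)$. In 1972 and 1973, J. S. Wilson \cite{wilson} and I. Z. Golubchik \cite{golubchik} removed this condition for commutative rings. They showed that for $n\geq 3$ a subgroup $H$ of $\GL_n(R)$ satisfies
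\begin{equation}\label{eqsct}
H\text{ is E-normal}~\Leftrightarrow~\E_n(R,I)\subseteq H\subseteq \C_n(R,I)\text{ for an ideal }I.
\end{equation}
The ideal $I$ is unique and is called the level of $H$. Sandwich classifications of this kind were later found for the other classical groups. In 2018, R. Preusser \cite{preusser} proved one for the odd unitary groups of V. A. Petrov \cite{petrov} of Witt index at least $3$ over commutative rings.

Such theorems leave two questions unanswered. The first is the structure of the layers $\C_n(R,I)/\E_n(R,I)$. The top layer is the nonstable $K_1$-group $\GL_n(R)/\E_n(R)$. The second is which E-normal subgroups are normal. Preusser \cite[\S1]{preusser} points out that this is unknown even for $\GL_n$ over a commutative ring.

In 1984, A. W. Mason \cite{mason} gave examples of E-normal subgroups that are not normal. In 1989, W. van der Kallen \cite{vdk} showed that nonstable $K_1$ can be nonabelian. In 1991, A. Bak \cite{bak} proved that $\SL_n(R)/\E_n(R)$ is nilpotent if $R$ has finite Bass--Serre dimension. This was extended to Chevalley groups by R. Hazrat and N. Vavilov \cite{hv} in 2003, to the relative groups by Bak, Hazrat and Vavilov \cite{bhv} in 2009, and to isotropic groups by E. Voronetsky \cite{vor1,vor2} in 2026. To our knowledge, all known bounds for the nilpotency class or the derived length of these groups depend on the dimension of the ring. For the nilpotency class this cannot be avoided, see the last remark of Section 5.

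In this paper we show that solvability does not depend on the dimension. If $R$ is any commutative ring and $n\geq 3$, then the derived series of $\GL_n(R)$ reaches the elementary subgroup after at most $2n+2$ steps:
\begin{equation}\label{eqmain}
\GL_n(R)^{(2n+2)}=\E_n(R).
\end{equation}
Every layer $\C_n(R,I)/\E_n(R,I)$ is solvable of derived length at most $2n+3$. We prove analogous bounds for all Chevalley groups of classical type and rank at least $2$ (Theorem \ref{thmsolv} and Corollary \ref{corlayer}).

The same method applies to the second question. Suppose that $R$ is an algebra over a perfect field in which $-1$ is a sum of $s$ squares, with $s$ minimal. We prove that for every ideal $I$
\begin{equation}\label{eqexp}
[\GL_n(R),\GL_n(R,I)]/\E_n(R,I)\text{ has exponent dividing }\prod_{m=n}^{2n-1}(s\cdot m!)^3.
\end{equation}
The primes dividing this number are those below $2n$, and each of them is needed. From \eqref{eqexp} we obtain a classification of the normal subgroups of $\GL_n(R)$ up to quotients of bounded exponent (Theorem \ref{thmnormal}). We do not determine the normal subgroups exactly. We also do not treat the exceptional groups or the nonsplit unitary groups.

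Both \eqref{eqmain} and \eqref{eqexp} are laws, so it suffices to check them on generic matrices. This point of view comes from A. Stepanov's universal localization \cite{stepanov}. Generic matrices live over smooth rings, where nonstable $K_1$ is computed by $\A^1$-homotopy theory \cite{ahw2,ahw3,stavrova}. There we follow the outline of A. Zabrodsky's proof that compact classical groups are homotopy solvable \cite[\S2.6]{zabrodsky}. Commutators become elementary when the rank is doubled, and the kernel of each stabilization step is an image of a group of loops on a sphere. We show that such groups of loops on motivic spheres are nilpotent of class at most $3$. For topological spheres this is classical, cf.\ \cite{bg}, and our proof uses the groups introduced by F. Cohen \cite{cohen}. The use of Suslin's matrices to split $\SL_n$ up to torsion is due to A. Asok, J. Fasel and M. Hopkins \cite{afh}. The role of the primes below $2n$ is familiar from C. McGibbon's work on $\operatorname{SU}(n)$ \cite{mcgibbon}.

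Section 2 fixes notation and Section 3 collects what we need about classical groups. Section 4 deals with loops on spheres and with the kernels of stabilization. We prove \eqref{eqmain} in Section 5 and \eqref{eqexp} in Section 6.

\section{Notation}
All rings are commutative with $1$. In a group $\Gamma$ we write $[g,h]=ghg^{-1}h^{-1}$ and $[g_1,\dots,g_p]=[[g_1,\dots,g_{p-1}],g_p]$. The lower central series is $\Gamma=\gamma_1\Gamma\supseteq\gamma_2\Gamma\supseteq\dots$ and the derived series is $\Gamma=\Gamma^{(0)}\supseteq\Gamma^{(1)}\supseteq\dots$. The word $\delta_d$ in $2^d$ variables is defined by $\delta_0(x)=x$ and $\delta_{d+1}(\mathbf x,\mathbf y)=[\delta_d(\mathbf x),\delta_d(\mathbf y)]$. Its values generate $\Gamma^{(d)}$.

A field is \emph{nonreal} if $-1$ is a sum of squares in it. The least number of squares needed is its \emph{level}, which is a power of $2$. A ring that contains a nonreal field also contains a perfect one.

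\section{Classical groups}
\subsection{Elementary and congruence subgroups}
By a \emph{classical group} we mean one of the split group schemes
\[\GL_n,~\SL_n\quad(n\geq 3),\qquad \Sp_{2n}\quad(n\geq 2),\qquad \Spin_n\quad(n\geq 7)\]
over $\Z$. Let $G$ be a classical group and $I$ an ideal of a ring $R$. The \emph{elementary subgroup} $\E(G,R)$ is generated by the root elements $x_\alpha(a)$ with $a\in R$. It is normal in $G(R)$ by \cite{taddei}, and we set
\[K_1(G,R):=G(R)/\E(G,R).\]
The normal closure in $\E(G,R)$ of the $x_\alpha(a)$ with $a\in I$ is denoted by $\E(G,R,I)$. The kernel of $G(R)\to G(R/I)$ is denoted by $G(R,I)$.

For $G=\GL_n$ and $G=\SL_n$ we write $\E_n(R)$ and $\E_n(R,I)$. The group $\C_n(R,I)$ consists of the elements of $\GL_n(R)$ that are scalar modulo $I$. The subgroup $\E_n(R,I)$ is normal in $\GL_n(R)$, and by \cite{vaserstein}
\begin{equation}\label{eqscf}
[\C_n(R,I),\E_n(R)]=[\E_n(R,I),\E_n(R)]=\E_n(R,I).
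\end{equation}

\begin{lemma}\label{lemsplit}
Let $J$ be an ideal of a ring $A$ such that the ring homomorphism $A\to A/J$ has a section. Then $\E(G,A)\cap G(A,J)=\E(G,A,J)$.
\end{lemma}
\begin{proof}
Write $A=A_0\oplus J$, where $A_0$ is a subring. Each root element is the product of one with parameter in $J$ and one with parameter in $A_0$. Hence $\E(G,A)=\E(G,A,J)\E(G,A_0)$. The group $\E(G,A_0)$ injects into $G(A/J)$, and the assertion follows.
\end{proof}

The next result is the central step of the localization--completion method.

\begin{theorem}[A. Bak \cite{bak}, R. Hazrat and N. Vavilov \cite{hv}]\label{thmloc}
Let $G\neq\GL_n$ be a classical group, $A$ a finitely generated ring, $N\in A$, and $\widehat A$ the $N$-adic completion of $A$. If $g\in G(A)$ becomes elementary over $A[1/N]$ and $h\in G(A)$ becomes elementary over $\widehat A$, then $[g,h]\in\E(G,A)$.
\end{theorem}

\subsection{Stabilization}
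\begin{definition}\label{defchain}
To a classical group $G$ we attach a number $r=r(G)$ and a chain of standard embeddings $G_0\subset G_1\subset\dots\subset G_r$ as follows.
\[
\begin{array}{c|c|c|c}
G&G_i&r(G)&G_r\\\hline
\GL_n,\ \SL_n&\SL_{n+i}&n&\SL_{2n}\\
\Sp_{2n}&\Sp_{2(n+i)}&n&\Sp_{4n}\\
\Spin_n,\ n\text{ even}&\Spin_{n+i}&n&\Spin_{2n}\\
\Spin_n,\ n\text{ odd}&\Spin_{n+i}&n+2&\Spin_{2n+2}
\end{array}
\]
\end{definition}

\begin{lemma}\label{lemwh}
For any ring $R$ we have $G(R)^{(1)}\subseteq G_0(R)\cap\E(G_r,R)$.
\end{lemma}
\begin{proof}
For $\GL_n$ and $\SL_n$ this is the Whitehead lemma. In the other cases $G_r$ has type $C_{2l}$ or $D_{2l}$, and $G$ lies in the subsystem subgroup $G'$ of type $C_l$ or $D_l$ that belongs to the first $l$ coordinates. Let $w\in\E(G_r,\Z)$ represent the element of the Weyl group that exchanges the first $l$ and the last $l$ coordinates. Then $wG'w^{-1}$ centralizes $G'$. Since $\E(G_r,R)$ is normal, all $g,h\in G(R)$ satisfy $[g,h]\equiv[g,whw^{-1}]=1$ modulo $\E(G_r,R)$.
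\end{proof}

The split affine quadrics are defined by
\[Q_{2m-1}:\ \sum_{i=1}^m x_iy_i=1,\qquad\qquad Q_{2m}:\ \sum_{i=1}^m x_iy_i=z(1-z).\]

\begin{lemma}\label{lemquot}
Over a field, each quotient $G_{i+1}/G_i$ is isomorphic to a quadric $Q_j$ with $j\geq 7$, and $G_{i+1}\to Q_j$ has sections locally in the Nisnevich topology.
\end{lemma}
\begin{proof}
In every characteristic one has
\[\SL_{m+1}/\SL_m\cong Q_{2m+1},\qquad \Sp_{2m+2}/\Sp_{2m}\cong Q_{4m+3},\qquad \Spin_{m+1}/\Spin_m\cong Q_m,\]
see \cite{ahw2,asok}. For every extension field $F$ the group $G_{i+1}(F)$ is transitive on $Q_j(F)$. In the first two cases this is linear algebra. In the third it follows from Witt's theorem and the surjectivity of the spinor norm of a hyperbolic form. As $G_{i+1}\to Q_j$ is smooth, Hensel's lemma gives the local sections.
\end{proof}

\section{Loops on motivic spheres}
Throughout this section $k$ is a perfect field. A \emph{space} is a simplicial presheaf on the category of smooth $k$-schemes.

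\subsection{Results from $\A^1$-homotopy theory}
We write $L$ for motivic localization, $[X,Z]$ for pointed $\A^1$-homotopy classes, $\Sigma X=S^1\wedge X$, and $\Gm$ for the multiplicative group pointed by $1$. For a space $W$ and a pointed space $Z$ set
\[\pi(W,Z):=[\Sigma(W_+),Z].\]
This is the group of free $\A^1$-homotopy classes of maps $W\to\Omega LZ$. It is contravariant in $W$ and covariant in $Z$. We write $BG$ for the classifying space of Nisnevich locally trivial $G$-torsors. We write $J(Y)$ for the James construction, that is, the free monoid on a pointed space $Y$.

\begin{theorem}\label{thmcite}
The following hold.
\begin{enumerate}[(i)]
\item There are $\A^1$-weak equivalences $Q_{2m-1}\simeq\A^m\setminus 0\simeq S^{m-1}\wedge\Gm^{\wedge m}$ and $Q_{2m}\simeq S^m\wedge\Gm^{\wedge m}$.
\item Let $A$ be a smooth $k$-algebra, $X=\Spec A$ and $Q=G_{i+1}/G_i$. There are natural isomorphisms $\pi(X,BG_i)\cong K_1(G_i,A)$. If $f:Q\to BG_i$ classifies the torsor $G_{i+1}\to Q$, then the sequence of groups
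\[\pi(X,Q)\xrightarrow{~f_*~}K_1(G_i,A)\longrightarrow K_1(G_{i+1},A)\]
is exact.
\item If $Y$ is a pointed space whose sections are connected, then the natural multiplicative map $J(Y)\to\Omega L\Sigma Y$ is an $\A^1$-weak equivalence.
\item If $S=S^a\wedge\Gm^{\wedge b}$ with $a\geq 2$ and $b\geq 1$, then the ring $[S,S]$ is the Grothendieck--Witt ring $\GW(k)$. The $j$-th power map of one factor $\Gm$ corresponds to $\sum_{i=0}^{j-1}\langle(-1)^i\rangle$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (i) see \cite{adf}. By \cite[\S2]{ahw2} and \cite[\S2]{ahw3}, whose hypotheses hold by Lemma \ref{lemquot}, the sequence $Q\to BG_i\to BG_{i+1}$ is an $\A^1$-fibre sequence. By the same references, $\pi(X,BG_i)$ is the quotient of $G_i(A)$ by the elements $g(1)$ with $g(t)\in G_i(A[t])$ and $g(0)=1$. These elements form the group $\E(G_i,A)$, because $K_1(G_i,A[t])=K_1(G_i,A)$ by \cite{stavrova}. This gives (ii). Assertion (iii) follows from James's theorem and \cite[Theorem 6.46]{morel}, see \cite[\S3]{aww}. For (iv) see \cite[Corollary 6.43 and Lemma 3.14]{morel}.
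\end{proof}

The base point of $Q$ plays no role in (i), since $G_{i+1}(k)$ is transitive on $Q(k)$.

\subsection{Commutators of loops}
In this subsection $Y=S^a\wedge\Gm^{\wedge b}$ with $a\geq 1$, and $P=\Omega L\Sigma Y$. Let $\iota:Y\to P$ be the canonical map. For $t\geq 0$ let $a_1,\dots,a_t\in\pi(Y^t,\Sigma Y)$ be the composites of $\iota$ with the projections $Y^t\to Y$. Let $\mu_t:Y^t\to P$ be their product $a_1\cdots a_t$.

\begin{lemma}\label{lemsym}
\begin{enumerate}[(i)]
\item The reduced diagonal $Y\to Y\wedge Y$ is null-homotopic.
\item Every even permutation of the factors of $Y^{\wedge 4}$ is $\A^1$-homotopic to the identity.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The reduced diagonal of $Y$ has the null-homotopic map $S^1\to S^1\wedge S^1$ as a smash factor.

(ii) It suffices to treat the cyclic permutation of $Y^{\wedge 3}$. This map is a composite of cyclic permutations of three factors $S^1$ and of three factors $\Gm$. The former have degree $1$ and so are homotopic to the identity. On $(S^1\wedge\Gm)^{\wedge 3}\simeq\A^3/(\A^3\setminus 0)$ the cyclic permutation is given by a matrix in $\E_3(\Z)$, so it is $\A^1$-homotopic to the identity. Hence the cyclic permutation of $\Gm^{\wedge 3}$ becomes the identity after smashing with $S^3$. Since $a\geq 1$, the space $Y^{\wedge 3}$ has $S^3$ as a smash factor.
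\end{proof}

\begin{lemma}\label{lemdetect}
For every $q\geq 1$ and every pointed space $Z$, the maps $\mu_{t_1}\times\dots\times\mu_{t_q}$ induce an injective homomorphism
\[\pi(P^q,Z)\longrightarrow\prod_{t_1,\dots,t_q\geq 0}\pi(Y^{t_1}\times\dots\times Y^{t_q},Z).\]
\end{lemma}
\begin{proof}
By Theorem \ref{thmcite}(iii) we may replace $P$ by $J=J(Y)$ and $\mu_t$ by the multiplication map $Y^t\to J$. Let $J_t\subseteq J$ consist of the words of length at most $t$. Then $\mu_t$ factors through $J_t$, and its composite with $J_t\to J_t/J_{t-1}=Y^{\wedge t}$ is the quotient map $Y^t\to Y^{\wedge t}$. The suspension of this quotient map has a homotopy section, by the usual splitting of the suspension of a product. These sections give a map
\[\bigvee_{t\geq 1}\Sigma Y^{\wedge t}\longrightarrow\bigvee_{t\geq 1}\Sigma Y^t\longrightarrow\Sigma J.\]
It respects the filtrations and is the identity on their quotients. On sections it is therefore a homology isomorphism of simply connected simplicial sets, and hence a weak equivalence.

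Set $W:=\coprod_{t\geq 0}Y^t$. Since $\Sigma(J_+)\simeq\Sigma J\vee S^1$, we have shown that $\Sigma(W_+)\to\Sigma(J_+)$ has a homotopy section. The same is then true of $\Sigma(W_+\wedge V_+)\to\Sigma(J_+\wedge V_+)$ for every space $V$. Replacing one factor at a time, we obtain a homotopy section of $\Sigma((W^q)_+)\to\Sigma((J^q)_+)$. Thus $\pi(J^q,Z)\to\pi(W^q,Z)$ is injective.
\end{proof}

\begin{lemma}\label{lemcohen}
The subgroup $\Gamma_t$ of $\pi(Y^t,\Sigma Y)$ generated by $a_1,\dots,a_t$ is nilpotent of class at most $3$.
\end{lemma}
\begin{proof}
{\bf Step 1.} The commutator map $P\times P\to P$ is null-homotopic on $P\vee P$, so it factors through $P\wedge P$. Let $c$ be an iterated commutator, with any bracketing, of $p$ distinct letters. By induction there is a pointed map $\bar c:Y^{\wedge p}\to P$ such that, for all indices $i_1,\dots,i_p$, the element $c(a_{i_1},\dots,a_{i_p})$ is the composite of $\bar c$ with
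\[Y^t\longrightarrow Y^{\wedge p},\qquad(y_1,\dots,y_t)\longmapsto y_{i_1}\wedge\dots\wedge y_{i_p}.\]
Lemma \ref{lemsym} now has two consequences.
\begin{enumerate}[(a)]
\item If two of the indices are equal, then $c(a_{i_1},\dots,a_{i_p})=1$.
\item If $p=4$, then $c(a_{i_1},\dots,a_{i_4})$ does not change under an even permutation of its arguments.
\end{enumerate}

{\bf Step 2.} A group has class less than $p$ if all left-normed commutators of weight $p$ in its generators are trivial. By (a) it therefore suffices to show that $[a_{i_1},\dots,a_{i_4}]=1$ for distinct indices. We may assume that the indices are $1,2,3,4$.

Let $\Gamma=\langle a_1,a_2,a_3,a_4\rangle$. By (a) we have $\gamma_5\Gamma=1$. Hence $\gamma_4\Gamma$ is the component of degree $4$ of the graded Lie ring of $\Gamma$. We write it additively and set
\[x:=[a_1,a_2,a_3,a_4],\qquad y:=[[a_1,a_2],[a_3,a_4]].\]
The Jacobi identity and (b) give
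\[0=[a_1,a_2,a_3,a_4]+[a_2,a_3,a_1,a_4]+[a_3,a_1,a_2,a_4]=3x\]
and
\[y=[a_1,a_2,a_3,a_4]-[a_1,a_2,a_4,a_3]=x+[a_2,a_1,a_4,a_3]=2x.\]
By (b) we also have $y=[[a_3,a_4],[a_1,a_2]]=-y$. Hence $4x=0$, and so $x=0$.
\end{proof}

\begin{proposition}\label{proploop}
Let $W$ be a space.
\begin{enumerate}[(i)]
\item The group $\pi(W,\Sigma Y)$ is nilpotent of class at most $3$.
\item Let $f:\Sigma Y\to Z$ be a pointed map whose order in the group $[\Sigma Y,Z]$ divides $d$. Then the image of $f_*:\pi(W,\Sigma Y)\to\pi(W,Z)$ has exponent dividing $d^3$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $p_1,\dots,p_4\in\pi(P^4,\Sigma Y)$ be the projections. Their restrictions to $Y^{t_1}\times\dots\times Y^{t_4}$ lie in $\Gamma_{t_1+\dots+t_4}$. Lemmas \ref{lemcohen} and \ref{lemdetect} give $[p_1,p_2,p_3,p_4]=1$. Any four elements of $\pi(W,\Sigma Y)$ are the pullbacks of $p_1,\dots,p_4$ along a map $W\to P^4$, so their commutator is trivial.

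(ii) Each $f_*(a_i)$ is a pullback of the adjoint $Y\to\Omega LZ$ of $f$, so its order divides $d$. Thus the abelianization of $f_*(\Gamma_t)$ has exponent dividing $d$, and so has each lower central factor. By Lemma \ref{lemcohen}, the exponent of $f_*(\Gamma_t)$ divides $d^3$.

Let $p\in\pi(P,\Sigma Y)$ be the class of the identity map. The restriction of $f_*(p)$ along $\mu_t$ lies in $f_*(\Gamma_t)$. Lemma \ref{lemdetect} gives $f_*(p)^{d^3}=1$. Every element of $\pi(W,\Sigma Y)$ is a pullback of $p$, and the assertion follows.
\end{proof}

\subsection{The kernel of stabilization}
\begin{proposition}\label{propker}
Let $A$ be a smooth $k$-algebra and let $N_i$ be the kernel of $K_1(G_i,A)\to K_1(G_{i+1},A)$.
\begin{enumerate}[(i)]
\item The group $N_i$ is nilpotent of class at most $3$.
\item If $k$ is nonreal of level $s$ and $G_i=\SL_m$, then the exponent of $N_i$ divides $(s\cdot m!)^3$.
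\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{lemquot} and Theorem \ref{thmcite}(i), the quotient $Q=G_{i+1}/G_i$ is equivalent to $\Sigma Y$, where $Y=S^a\wedge\Gm^{\wedge b}$ with $a\geq 2$. By Theorem \ref{thmcite}(ii), $N_i$ is the image of $\pi(\Spec A,Q)$ under $f_*$. So (i) follows from Proposition \ref{proploop}(i).

For (ii) it suffices, by Proposition \ref{proploop}(ii), to show that the order of $f$ in $[Q,B\SL_m]$ divides $s\cdot m!$. Identify $Q=Q_{2m+1}$ with $\A^{m+1}\setminus 0$ in the homotopy category, and let $\psi\in[Q,Q]$ be the class of
\[(x_0,x_1,\dots,x_m)\longmapsto(x_0^{m!},x_1,\dots,x_m).\]
By Suslin's theorem \cite{suslin}, if a column $(x_0,\dots,x_m)$ over a ring is unimodular, then $(x_0^{m!},x_1,\dots,x_m)$ is a column of a matrix of determinant $1$. Applied to the coordinate ring of $Q$, this shows that $\psi$ factors through $\SL_{m+1}\to Q$ up to free homotopy. The torsor $\SL_{m+1}\to Q$ becomes trivial over $\SL_{m+1}$. Hence $f\circ\psi$ is freely null-homotopic, and therefore null-homotopic as a pointed map.

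Under $Q\simeq S^m\wedge\Gm^{\wedge(m+1)}$, the class $\psi$ is the $m!$-th power map of one factor $\Gm$. By Theorem \ref{thmcite}(iv) it equals $\frac{m!}{2}(1+\langle-1\rangle)$ in $\GW(k)$. We have $s(1+\langle-1\rangle)=2s$ in $\GW(k)$. Indeed, this is trivial in characteristic $2$. In other characteristics the sum of $2s$ squares is an isotropic Pfister form, and hence hyperbolic. Thus $\psi\circ s=s\cdot m!$ in $[Q,Q]$, and $(s\cdot m!)f=f\circ\psi\circ s=0$.
\end{proof}

\begin{corollary}\label{corsmooth}
Let $G$ be a classical group, $r=r(G)$, and $A$ a smooth $k$-algebra. Let $M$ be the image of $G(A)^{(1)}$ in $K_1(G_0,A)$.
\begin{enumerate}[(i)]
\item The group $M$ is solvable of derived length at most $2r$. Hence $G(A)^{(2r+1)}\subseteq\E(G,A)$.
\item If $G=\GL_n$ and $k$ is nonreal of level $s$, then the exponent of $M$ divides
\[e(n,s):=\prod_{m=n}^{2n-1}(s\cdot m!)^3.\]
\end{enumerate}
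\end{corollary}
\begin{proof}
Let $M_i$ be the kernel of $M\to K_1(G_i,A)$. Then $M_0=1$, and $M_r=M$ by Lemma \ref{lemwh}. The factor $M_{i+1}/M_i$ embeds into $N_i$. A group of class at most $3$ has derived length at most $2$. So both assertions follow from Proposition \ref{propker}.
\end{proof}

\section{Solvability of nonstable $K_1$}
We now pass from smooth algebras over fields to arbitrary rings.

\begin{theorem}\label{thmsolv}
Let $G$ be a classical group and $d=2r(G)+2$.
\begin{enumerate}[(i)]
\item For every commutative ring $R$ and every ideal $I$ of $R$,
\[G(R,I)^{(d)}\subseteq\E(G,R,I).\]
In particular, $K_1(G,R)$ is solvable of derived length at most $d$.
\item There is a number $\ell$, depending only on $G$, such that for every commutative ring $R$ each value of $\delta_d$ on $G(R)$ is a product of at most $\ell$ root elements.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $A$ be the coordinate ring of the product of $2^d$ copies of $G$. It is a smooth $\Z$-algebra. The projections are elements $x_1,\dots,x_{2^d}\in G(A)$. Write
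\[\delta_d(x_1,\dots,x_{2^d})=[g,h],\]
where $g$ and $h$ are values of $\delta_{2r(G)+1}$. Note that $g,h\in G_0(A)$. In Step 1 we show that $[g,h]$ is elementary, and in Step 2 we specialize.

{\bf Step 1.} By Corollary \ref{corsmooth}(i) with $k=\Q$, the element $g$ is elementary over $A\otimes\Q$. Hence it is elementary over $A[1/N]$ for some squarefree integer $N\geq 2$.

By Corollary \ref{corsmooth}(i) with $k=\mathbb F_p$, the element $h$ is elementary over $A/pA$ for every prime $p$. Hence it is elementary over $A/NA=\prod_{p\mid N}A/pA$. Let $\widehat A$ be the $N$-adic completion of $A$. Lifting root elements, we obtain
\[h\in\E(G_0,\widehat A)\,G_0(\widehat A,N\widehat A).\]
The ideal $N\widehat A$ lies in the Jacobson radical of $\widehat A$. So each element of $G_0(\widehat A,N\widehat A)$ lies in the big cell, and is a product of root elements and an element of the split maximal torus. As $G_0$ is simply connected, such an element is elementary. Thus $h$ is elementary over $\widehat A$, and Theorem \ref{thmloc} gives $[g,h]\in\E(G,A)$.

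{\bf Step 2.} Let $J$ be the kernel of the homomorphism $A\to\Z$ that sends each $x_i$ to $1$. Then $[g,h]\in G(A,J)$, and so $[g,h]\in\E(G,A,J)$ by Lemma \ref{lemsplit}.

Given $\sigma_1,\dots,\sigma_{2^d}\in G(R,I)$, there is a ring homomorphism $A\to R$ that sends $x_i$ to $\sigma_i$ for all $i$. It maps $J$ into $I$. Hence $\delta_d(\sigma_1,\dots,\sigma_{2^d})\in\E(G,R,I)$, which proves (i). For (ii), let $\ell$ be the length of one factorization of $[g,h]$ into root elements over $A$, and specialize with $I=R$.
\end{proof}

\begin{corollary}\label{corlayer}
Let $R$ be a commutative ring.
\begin{enumerate}[(i)]
\item If $n\geq 3$, then $\GL_n(R)^{(2n+2)}=\E_n(R)$. In particular, $\E_n(R)$ is the largest perfect subgroup of $\GL_n(R)$.
\item If $G$ is a classical group and $H$ is a subgroup of $G(R)$, then $H^{(2r(G)+3)}\subseteq[H,\E(G,R)]$.
\item If $n\geq 3$ and $I$ is an ideal of $R$, then $\C_n(R,I)/\E_n(R,I)$ is solvable of derived length at most $2n+3$.
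\end{enumerate}
\end{corollary}
\begin{proof}
Assertion (i) follows from Theorem \ref{thmsolv}, since $\E_n(R)$ is perfect. For (ii), note that $H^{(2r(G)+2)}\subseteq H\cap\E(G,R)$. Assertion (iii) follows from (ii) and \eqref{eqscf}.
\end{proof}

\begin{remark}
The second derived subgroup of the split orthogonal group $\operatorname{O}_n(R)$ lies in the image of $\Spin_n(R)$. So (ii) holds for $\operatorname{O}_n(R)$ with the bound increased by $2$. Now let $H$ be an E-normal subgroup of a symplectic or split orthogonal group of Witt index at least $3$. By the main theorem of \cite{preusser} and the standard commutator formula recalled there, the right hand side of (ii) is the elementary subgroup whose level is that of $H$. Hence all sandwich layers of these groups are solvable of bounded derived length as well.

No such result holds for all of Petrov's groups. Suppose that the odd part $V_0$ carries the zero form and the maximal odd form parameter. Then restriction to $V_0$ maps the odd unitary group onto $\GL(V_0)$ and kills the elementary subgroup.
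\end{remark}

\begin{remark}
In Theorem \ref{thmsolv}, solvability cannot be replaced by nilpotency. Let $n\geq 7$, and let $R_q$ be the ring of continuous real functions on the $q$-th power of the compact group $\Spin(n)$. The $q$ projections define elements of $\SL_n(R_q)$. By a theorem of V. K. Rao \cite{rao}, their $q$-fold commutator is not null-homotopic, and so it is not elementary. Hence $K_1(\SL_n,\prod_qR_q)$ is not nilpotent.
\end{remark}

\section{Normal subgroups of the general linear group}
In this section $n\geq 3$. For an ideal $I$ of a ring $R$ set
\[\D_n(R,I):=[\GL_n(R),\GL_n(R,I)].\]
This is a normal subgroup of $\GL_n(R)$, and it contains $\E_n(R,I)$ by \eqref{eqscf}.

\begin{theorem}\label{thmexp}
Let $k$ be a perfect nonreal field of level $s$, let $R$ be a commutative $k$-algebra and $I$ an ideal of $R$. Then the exponent of $\D_n(R,I)/\E_n(R,I)$ divides $e(n,s)$.
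\end{theorem}
\begin{proof}
An element of $\D_n(R,I)$ has the form $\sigma=\prod_{i=1}^t[g_i,h_i]^{\pm1}$ with $g_i\in\GL_n(R)$ and $h_i\in\GL_n(R,I)$. Let $A$ be the coordinate ring of $\GL_n^{2t}$ over $k$, with generic matrices $x_1,y_1,\dots,x_t,y_t$. Let $c=\prod_{i=1}^t[x_i,y_i]^{\pm1}$, with the same signs. Corollary \ref{corsmooth}(ii) gives $c^{e(n,s)}\in\E_n(A)$.

Let $J$ be the ideal of $A$ generated by the entries of the matrices $y_i-1$. Then $A/J$ is the coordinate ring of $\GL_n^t$, so $A\to A/J$ has a section. Moreover $c\in\GL_n(A,J)$. Lemma \ref{lemsplit} gives $c^{e(n,s)}\in\E_n(A,J)$. The homomorphism $A\to R$ with $x_i\mapsto g_i$ and $y_i\mapsto h_i$ maps $J$ into $I$. Hence $\sigma^{e(n,s)}\in\E_n(R,I)$.
\end{proof}

The number $e(n,s)$ is surely not optimal, but its set of prime divisors is.

\begin{proposition}\label{propsharp}
For every prime $p<2n$ there are a commutative $\mathbb C$-algebra $R$ and $g,h\in\GL_n(R)$ such that the order of $[g,h]$ modulo $\E_n(R)$ is divisible by $p$.
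\end{proposition}
\begin{proof}
Choose a multiple $m$ of $p$ with $n\leq m\leq 2n-1$, and set $j:=m+1-n$. Then $1\leq j\leq n$. Let $R$ be the ring of continuous complex functions on $X=S^{2n-1}\times S^{2j-1}$. Let $g,h\in\GL_n(R)$ be obtained from generators of $\pi_{2n-1}(\U(n))$ and $\pi_{2j-1}(\U(j))$ by composing with the projections.

The homotopy class of $[g,h]:X\to\U(m)$ is the image of the Samelson product of these generators under the injection $\pi_{2m}(\U(m))\to[X,\U(m)]$. By Bott's theorem \cite{bott}, this Samelson product is $(n-1)!\,(j-1)!$ times a generator of $\pi_{2m}(\U(m))\cong\Z/m!$. Its order is $m\binom{m-1}{n-1}$, which is divisible by $p$. Since elementary matrices are null-homotopic, the assertion follows.
\end{proof}

\begin{remark}
Theorem \ref{thmexp} fails for real rings. Let $R$ be the ring of continuous real functions on the unit quaternions $S^3$. Let $g\in\GL_4(R)$ be left multiplication and let $h\in\GL_4(R)$ be quaternionic conjugation. Left and right multiplication form a basis of $\pi_3(\SO(4))\cong\Z^2$, and $[g,h]$ represents their sum. Hence $[g,h]$ has infinite order modulo $\E_4(R)$.
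\end{remark}

\begin{definition}
For $\sigma\in\C_n(R,I)$ let $u(\sigma)$ be the unit of $R/I$ such that $\sigma$ reduces to the scalar matrix $u(\sigma)$. For $g\in\GL_n(R)$ set
\[\{g,u(\sigma)\}:=[g,\sigma]\D_n(R,I)\in\GL_n(R,I)/\D_n(R,I).\]
The group on the right is central in $\GL_n(R)/\D_n(R,I)$. Hence this expression is multiplicative in $g$ and in $\sigma$. It is trivial for $\sigma\in\GL_n(R,I)$, so it depends only on $g$ and $u(\sigma)$.
\end{definition}

The description of the normal subgroups now follows from \eqref{eqsct} and Theorem \ref{thmexp}.

\begin{theorem}\label{thmnormal}
Let $R$ be a commutative algebra over a perfect nonreal field of level $s$, and let $n\geq 3$.
\begin{enumerate}[(i)]
\item Let $H$ be a normal subgroup of $\GL_n(R)$ of level $I$. Then $H^\sharp:=H\D_n(R,I)$ is a normal subgroup of level $I$, and the exponent of $H^\sharp/H$ divides $e(n,s)$.
\item The groups $H^\sharp$ of level $I$ are exactly the subgroups $K$ such that
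\[\D_n(R,I)\subseteq K\subseteq\C_n(R,I)\quad\text{and}\quad\{\GL_n(R),u(K)\}\subseteq K/\D_n(R,I).\]
The second condition holds automatically if $K\subseteq\GL_n(R,I)$.
\item If $\GL_n(R,I)/\E_n(R,I)$ has no element of prime order less than $2n$, then $\D_n(R,I)=\E_n(R,I)$, and (ii) lists all normal subgroups of level $I$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) The group $H^\sharp$ is a product of two normal subgroups that lie between $\E_n(R,I)$ and $\C_n(R,I)$. So it is normal of level $I$. As $\E_n(R,I)\subseteq H$, the group $H^\sharp/H$ is a quotient of $\D_n(R,I)/\E_n(R,I)$. Now apply Theorem \ref{thmexp}.

(ii) The groups $H^\sharp$ of level $I$ are the normal subgroups between $\D_n(R,I)$ and $\C_n(R,I)$. A subgroup $K$ in this interval is normal if and only if $[g,\sigma]\in K$ for all $g\in\GL_n(R)$ and $\sigma\in K$. This is the stated condition.

(iii) Since $s$ is a power of $2$, all prime divisors of $e(n,s)$ are less than $2n$. By Theorem \ref{thmexp} the group $\D_n(R,I)/\E_n(R,I)$ is therefore trivial. Hence $H^\sharp=H$ for every normal subgroup $H$ of level $I$.
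\end{proof}

\begin{thebibliography}{99}
\bibitem{asok} A. Asok, \emph{Affine representability of quadrics revisited}, J. Algebra 608 (2022).
\bibitem{adf} A. Asok, B. Doran, J. Fasel, \emph{Smooth models of motivic spheres and the clutching construction}, Int. Math. Res. Not. (2017).
\bibitem{afh} A. Asok, J. Fasel, M. J. Hopkins, \emph{Localization and nilpotent spaces in $\A^1$-homotopy theory}, Compos. Math. 158 (2022).
\bibitem{ahw2} A. Asok, M. Hoyois, M. Wendt, \emph{Affine representability results in $\A^1$-homotopy theory II: principal bundles and homogeneous spaces}, Geom. Topol. 22 (2018).
\bibitem{ahw3} A. Asok, M. Hoyois, M. Wendt, \emph{Affine representability results in $\A^1$-homotopy theory III: finite fields and complements}, Algebr. Geom. 7 (2020).
\bibitem{aww} A. Asok, K. Wickelgren, B. Williams, \emph{The simplicial suspension sequence in $\A^1$-homotopy}, Geom. Topol. 21 (2017).
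\bibitem{bak} A. Bak, \emph{Nonabelian $K$-theory: the nilpotent class of $K_1$ and general stability}, $K$-Theory 4 (1991).
\bibitem{bhv} A. Bak, R. Hazrat, N. Vavilov, \emph{Localization-completion strikes again: relative $K_1$ is nilpotent by abelian}, J. Pure Appl. Algebra 213 (2009).
\bibitem{bass} H. Bass, \emph{$K$-theory and stable algebra}, Publ. Math. IH\'ES 22 (1964).
\bibitem{bg} I. Berstein, T. Ganea, \emph{Homotopical nilpotency}, Illinois J. Math. 5 (1961).
\bibitem{bott} R. Bott, \emph{A note on the Samelson product in the classical groups}, Comment. Math. Helv. 34 (1960).
\bibitem{cohen} F. R. Cohen, \emph{On combinatorial group theory in homotopy}, Contemp. Math. 188 (1995).
\bibitem{golubchik} I. Z. Golubchik, \emph{The full linear group over an associative ring}, Uspekhi Mat. Nauk 28 (1973).
\bibitem{hv} R. Hazrat, N. Vavilov, \emph{$K_1$ of Chevalley groups are nilpotent}, J. Pure Appl. Algebra 179 (2003).
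\bibitem{vdk} W. van der Kallen, \emph{A module structure on certain orbit sets of unimodular rows}, J. Pure Appl. Algebra 57 (1989).
\bibitem{mason} A. W. Mason, \emph{On nonnormal subgroups of $\GL_n(A)$ which are normalized by elementary matrices}, Illinois J. Math. 28 (1984).
\bibitem{mcgibbon} C. A. McGibbon, \emph{Homotopy commutativity in localized groups}, Amer. J. Math. 106 (1984).
\bibitem{morel} F. Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.
\bibitem{petrov} V. A. Petrov, \emph{Odd unitary groups}, J. Math. Sci. 130 (2005).
\bibitem{preusser} R. Preusser, \emph{The E-normal structure of Petrov's odd unitary groups over commutative rings}, arXiv preprint (2018).
\bibitem{rao} V. K. Rao, \emph{$\Spin(n)$ is not homotopy nilpotent for $n\geq 7$}, Topology 32 (1993).
\bibitem{stavrova} A. Stavrova, \emph{Homotopy invariance of non-stable $K_1$-functors}, J. $K$-Theory 13 (2014).
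\bibitem{stepanov} A. Stepanov, \emph{Structure of Chevalley groups over rings via universal localization}, J. Algebra 450 (2016).
\bibitem{suslin} A. A. Suslin, \emph{On stably free modules}, Math. USSR Sb. 31 (1977).
\bibitem{taddei} G. Taddei, \emph{Normalit\'e des groupes \'el\'ementaires dans les groupes de Chevalley sur un anneau}, Contemp. Math. 55 (1986).
\bibitem{vaserstein} L. N. Vaserstein, \emph{On the normal subgroups of $\GL_n$ over a ring}, Lecture Notes in Math. 854, Springer, 1981.
\bibitem{vor1} E. Voronetsky, \emph{Nilpotency of locally isotropic $K_1$-functor}, arXiv:2608.17488 (2026).
\bibitem{vor2} E. Voronetsky, \emph{Solvability of isotropic $K_1$-functor over semilocal rings}, arXiv:2609.25124 (2026).
\bibitem{wilson} J. S. Wilson, \emph{The normal and subnormal structure of general linear groups}, Proc. Cambridge Philos. Soc. 71 (1972).
\bibitem{zabrodsky} A. Zabrodsky, \emph{Hopf spaces}, North-Holland Math. Studies 22, North-Holland, 1976.
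\end{thebibliography}

\end{document}
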